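\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Classification of nematic point defects]{A classification of the point defects of nematic liquid crystals with nearly equal elastic constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the Frank constants are equal, Brezis, Coron and Lieb proved that every singularity of an energy minimizing director field is asymptotic to a rotation of $\pm x/|x|$. For unequal constants the monotonicity formula behind this theorem is not available. We classify the point defects for all Frank constants in a neighbourhood of the one-constant case. We determine all minimizers in $\R^3$, and we prove that a minimizer in any domain has a unique homogeneous tangent map at each singular point. If $k_1\ne k_2$, exactly three types occur: a radial hedgehog, a hyperbolic hedgehog, and a hedgehog twisted by an angle close to $\arccos(-1/4)$. The twisted type is the only stable one if $k_1>k_2$ and the only unstable one if $k_1<k_2$. If $k_1=k_2$, a continuum of types survives. Along the way we prove a stability inequality conjectured by Bousquet and Lamy. Finally, near the one-constant case, we show that the Landau-de Gennes energy with its original cubic term has local minimizers whose limits have only these defects.
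\end{abstract}

\maketitle

\section{Introduction}

A nematic liquid crystal is a fluid whose elongated molecules have a preferred direction at each point. Its most visible features are the defects, where this direction is undefined. In the Oseen-Frank theory the direction is a unit vector field $u$ on a domain $\Omega\subset\R^3$, with energy density
\begin{equation}\label{OF}
\frac{k_1}2(\dv u)^2+\frac{k_2}2(u\cdot\curl u)^2+\frac{k_3}2|u\times\curl u|^2+\frac{k_2+k_4}2\big(\tr(\na u)^2-(\dv u)^2\big).
\end{equation}
Here $k_1,k_2,k_3>0$ are the splay, twist and bend constants, and the last term is a null Lagrangian. We call $u\in W^{1,2}_{loc}(\Omega;S^2)$ a \emph{minimizer} if no compactly supported modification lowers its energy.

The Landau-de Gennes theory replaces $u$ by a field $Q$ with values in the space $S_0$ of symmetric traceless matrices. For a small parameter $L>0$, its energy is $E_L(Q)=\int_\Omega(f_E+L^{-1}f_B)\,dx$, where
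\begin{align*}
f_E&=\frac{L_1}2|\na Q|^2+\frac{L_2}2\p_jQ_{ij}\p_kQ_{ik}+\frac{L_3}2\p_jQ_{ik}\p_kQ_{ij}+\frac{L_4}2Q_{lk}\p_lQ_{ij}\p_kQ_{ij},\\
f_B&=-\frac{\mathsf a}2\tr Q^2-\frac{\mathsf b}3\tr Q^3+\frac{\mathsf c}4(\tr Q^2)^2,\qquad \mathsf a,\mathsf b,\mathsf c>0 .
\end{align*}
The minimum set of $f_B$ is $S_*=\{s_+(u\otimes u-\frac13I):u\in S^2\}$ for some $s_+>0$. On $S_*$-valued fields, $f_E$ equals \eqref{OF} with (see \cite{FH})
\begin{equation}\label{kL}
k_2=2s_+^2L_1-\tfrac23s_+^3L_4,\qquad k_1-k_2=s_+^2(L_2+L_3),\qquad k_3-k_1=2s_+^3L_4 .
\end{equation}
The limit $L\to0$ was studied by Majumdar and Zarnescu \cite{MZ} for $L_2=L_3=L_4=0$, and by Contreras and Lamy \cite{CL} for $L_4=0$. If $L_4\neq0$, then $E_L$ is unbounded below \cite{BM}, and Feng and Hong \cite{FH,FH2} replaced $f_E$ by coercive densities which agree with it on $S_*$. In all these works the minimizers converge to Oseen-Frank minimizers. Both theories thus lead to the same question: what do the singularities of such a minimizer look like?

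For $k_1=k_2=k_3$ the answer is complete. Minimizers are harmonic maps, and the monotonicity formula shows that singularities are isolated and that blow-up limits are homogeneous \cite{SU}. The limit is unique by Simon \cite{Si}. By Brezis, Coron and Lieb \cite{BCL} it has the form $\pm Rh$, where $R\in SO(3)$ and
\[
h(x):=x/|x| .
\]

For unequal constants much less is known. Hardt, Kinderlehrer and Lin \cite{HKL1,HKL2} proved that the singular set has dimension less than one. Almgren and Lieb \cite[\S6.1]{AL} observed that singularities remain isolated when the constants are nearly equal. Lin and Liu \cite{LL} singled out the missing monotonicity formula as the main obstacle to going further; their question on boundary regularity was recently answered in \cite{DFWW}. The map $h$ is minimizing if $k_1\le k_2$ \cite{Li,Ou} and is not minimizing if $k_1>k_2+k_3/8$ \cite{He}. Bousquet and Lamy \cite{BL} proved its minimality for $k_1$ slightly larger than $k_2$. We are not aware of any earlier published result showing, for unequal constants, that blow-up limits are homogeneous, or identifying a minimizing defect other than $\pm h$.

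We solve the classification problem when
\[
\delta:=|k_1/k_2-1|+|k_3/k_2-1|
\]
is small. The difficulty is that anisotropy destroys the symmetry $u\mapsto Ru$. A minimizer is still close to some $\pm Rh$ at each small scale $r$, but $R$ may drift without converging as $r\to0$. Let $R_{\psi,n}$ be the rotation by the angle $\psi$ about $n\in S^2$. We show that the drift is governed by
\begin{equation}\label{drift}
r\frac{d\psi}{dr}\approx-\frac25\,\frac{k_1-k_2}{k_2}\,\sin\psi\,(1+4\cos\psi).
\end{equation}
The key point is that the drift vanishes \emph{exactly} when $k_1=k_2$, although $k_3$ may differ from them. This comes from a hidden Cauchy-Riemann structure (Lemma \ref{L32}). It keeps \eqref{drift} valid even when $|k_1-k_2|$ is much smaller than $|k_3-k_2|$.

\begin{theorem}\label{T1}
There is $\delta_0>0$ such that, for $\delta\le\delta_0$, there are distinct maps $u_R\in C^\infty(\R^3\setminus\{0\};S^2)$, $R\in SO(3)$, with
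\[
\|u_R-Rh\|_{C^2(S^2)}\le C\delta,\qquad u_{ORO^{-1}}(x)=Ou_R(O^{-1}x)\quad(O\in SO(3)),
\]
which have the following properties.
\begin{enumerate}
\item[(i)] The nonconstant minimizers in $\R^3$ are exactly the maps $\pm u_R(\cdot-a)$, $a\in\R^3$. Each is the unique minimizer for its own boundary values in every bounded domain.
\item[(ii)] If $k_1=k_2$, every $u_R$ is homogeneous of degree zero.
\item[(iii)] If $k_1\ne k_2$, there is $\psi_*\in(0,\pi)$ with $|\cos\psi_*+\frac14|\le C\delta$ such that $u_R$ is homogeneous if and only if the angle of $R$ is $0$, $\psi_*$ or $\pi$.
\item[(iv)] If $k_1\neq k_2$ and $R=R_{\psi,n}$ has any other angle $\psi\in(0,\pi)$, then $u_R(e^tx)=u_{R_{\psi(t),n}}(x)$, where $\psi(t)$ moves strictly monotonically between two consecutive values among $0,\psi_*,\pi$. Its limit as $t\to-\infty$ is $\psi_*$ if $k_1>k_2$, and is $0$ or $\pi$ if $k_1<k_2$.
\end{enumerate}
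\end{theorem}

For $k_1\ne k_2$ we call the homogeneous maps $\pm u_R$ with angle $0$, $\psi_*$, $\pi$ \emph{radial}, \emph{twisted} and \emph{hyperbolic}, respectively. We call the twisted type \emph{attracting} if $k_1>k_2$, and the other two types attracting if $k_1<k_2$.

\begin{theorem}\label{T2}
Let $\delta\le\delta_0$, let $u$ be a minimizer in $\Omega$, and let $a$ be a singular point of $u$. Then there is a unique homogeneous map $U=\pm u_R$ such that, for small $x\neq0$,
\begin{equation}\label{rate}
\sum_{j=0}^2|x|^j\,\big|\na^j\big(u(a+x)-U(x)\big)\big|\le C_u|x|^\gamma ,
\end{equation}
where $\gamma>0$ depends only on the Frank constants. Suppose moreover that $k_1\ne k_2$.
\begin{enumerate}
\item[(i)] If $U$ is attracting and minimizers $u_j$ converge to $u$ in $W^{1,2}_{loc}(\Omega)$, then for large $j$ the map $u_j$ has exactly one singular point in a fixed ball about $a$, and it has the same type as $U$.
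\item[(ii)] If $U$ is not attracting, there are boundary values arbitrarily close to $U$ in $C^2(S^2)$ whose unique minimizer in $B_1$ has a single singular point, of attracting type.
\end{enumerate}
\end{theorem}

\begin{remark}
For $k_1>k_2$ and small $\delta$, the radial hedgehog is therefore minimizing, yet arbitrarily small changes of its boundary values turn it into a twisted defect. The fields $R_{\psi,n}h$ were used as trial functions by Lavrentovich and Terentjev \cite{LT}, and trial fields with $\psi=\psi(|x|)$ were studied by Paparini and Virga \cite{PV}. The angle $\arccos(-1/4)$ already arises within the latter ansatz. Our theorems assume no ansatz and no symmetry.
\end{remark}

To prove that the maps $u_R$ are minimizers we need the following inequality. It was conjectured by Bousquet and Lamy \cite{BL}, who proved it for maps with a single discontinuity.

\begin{theorem}\label{T3}
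There is $c>0$ such that every $w\in W^{1,2}(B_1;S^2)$ with $w=h$ on $\p B_1$ satisfies
\[
\int_{B_1}|\na w|^2\,dx-8\pi\ge c\inf_{a\in B_1}\int_{B_1}|\na w-\na h(\cdot-a)|^2\,dx .
\]
\end{theorem}

Finally we return to the Landau-de Gennes energy, with its cubic term left unchanged.

\begin{theorem}\label{T4}
Given $\mathsf a,\mathsf b,\mathsf c,L_1>0$, there are $M,\delta_1>0$ with the following property. Let $|L_2|+|L_3|+|L_4|\le\delta_1$, let $\Omega$ be smooth and bounded, and let $Q_0\in W^{1,2}(\Omega;S_*)$ have smooth trace. For all small $L$ there is a continuous $Q_L$ with $|Q_L|\le M$ which minimizes $E_L$ among all $Q\in W^{1,2}_{Q_0}(\Omega;S_0)$ with $|Q|\le M+1$. As $L\to0$, a subsequence converges strongly in $W^{1,2}$ to a map $Q_*$. In each ball of $\Omega$ we have $Q_*=s_+(u\otimes u-\frac13I)$, where $u$ is a minimizer to which Theorem \ref{T2} applies.
\end{theorem}

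By \eqref{kL}, the sign of $L_2+L_3$ decides which defects are attracting, and $L_4$ plays no part in this choice.

\begin{remark}
The number $\delta_0$ is obtained by compactness and is not explicit. We make no claim for constants far from the one-constant case. In particular, we do not decide whether singularities are isolated for arbitrary Frank constants.
\end{remark}

Section 2 contains the proof of Theorem \ref{T3} and a criterion for minimality. Section 3 derives the reduced equation. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and Theorem \ref{T4} in Section 5.

\section{The stability inequality and Proof of Theorem 3}

Put $\alpha=k_1/k_2-1$, $\beta=k_3/k_2-1$, $r=|x|$ and $\na_uu=(u\cdot\na)u$. Unit vector fields satisfy $|\na u|^2=\tr(\na u)^2+|\curl u|^2$ and $|u\times\curl u|=|\na_uu|$. After dividing \eqref{OF} by $k_2$ and discarding a null Lagrangian, we may therefore use the density $W[u]=W(u,\na u)$, where
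\begin{equation}\label{W}
W(u,p)=\tfrac12|p|^2+\tfrac\alpha2(\tr p)^2+\tfrac\beta2|pu|^2 .
\end{equation}
It is invariant under $u\mapsto-u$ and under $u\mapsto Ou(O^{-1}x)$, $O\in O(3)$. The Euler-Lagrange equation is
\begin{equation}\label{EL}
-\dv W_p[u]+W_u[u]=\Lambda u
\end{equation}
with a scalar multiplier $\Lambda$. We use three known facts. The first two are uniform for $\delta\le\frac12$; see \cite[\S3.3]{BL} for their use with varying constants.
\begin{enumerate}
\item[(F1)] \cite[\S2]{HKL1} There is $\varepsilon_0>0$ such that a minimizer with $\rho^{-1}\int_{B_\rho(a)}|\na u|^2\le\varepsilon_0$ is smooth in $B_{\rho/2}(a)$, and $\rho^j|\na^ju|\le C_j$ there.
\item[(F2)] \cite{HKL2} Any sequence of minimizers whose Frank constants converge has a subsequence converging strongly in $W^{1,2}_{loc}$ to a minimizer for the limiting constants.
\item[(F3)] \cite{BCL}, \cite[Theorem 2.2]{AL} If $\delta=0$, a minimizer in $\R^3$ is constant or equals $\pm Rh(\cdot-a)$ with $R\in SO(3)$.
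\end{enumerate}

Let $\dot H^1=\{v\in L^6(\R^3;\R^3):\na v\in L^2\}$, with norm $\|v\|=\|\na v\|_{L^2}$. We use Hardy's inequality $\int|v|^2/r^2\le4\|v\|^2$ freely. In this section a subscript $a$ or $b$ denotes translation, so that $h_a=h(\cdot-a)$. By scaling, $\|h_a-h\|^2=c_0|a|$ with $c_0>0$.

For a unit field $w$ put $\Pi=I-w\otimes w$. A computation in a frame with $w=e_3$ gives the identity underlying Lin's argument \cite{Li}:
\begin{equation}\label{q}
\begin{split}
q(w)&:=|\na w|^2+\tr(\na w)^2-(\dv w)^2\\
&=\tfrac12\big|\Pi(\na w+\na w^T)\Pi-(\dv w)\Pi\big|^2+|\na_ww|^2 .
\end{split}
\end{equation}
Define $\D(w)=\int_{\R^3}q(w)\,dx\ge0$.

\begin{lemma}\label{L21}
If $|w|=1$ and $v=w-h\in\dot H^1$, then
\begin{gather}
\D(w)=\|v\|^2-2\int\frac{|v|^2}{r^2},\label{D}\\
\int\frac{|v|^2}{r^2}=\int\Big(\frac{|v|^4}{r^2}+\frac{|v|^2\dv v}r+\frac{2v\cdot\na_ww}r\Big).\label{id}
\end{gather}
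\end{lemma}
\begin{proof}
We have $\na h=(I-h\otimes h)/r$ and $2h\cdot v=-|v|^2$. Expanding the first line of \eqref{q} gives $q(w)=q(v)+\frac2r\p_r|v|^2$. Since $\int q(v)=\|v\|^2$, an integration by parts in $r$ proves \eqref{D}.

Put $\sigma=w\cdot h=1-|v|^2/2$. Then $w\cdot\na|v|^2=2v\cdot\na_ww-(1+\sigma)|v|^2/r$ and $\dv w=2/r+\dv v$. Hence
\[
\dv\Big(\frac{|v|^2w}r\Big)=\frac{|v|^4-|v|^2}{r^2}+\frac{|v|^2\dv v}r+\frac{2v\cdot\na_ww}r .
\]
Every term on the right is integrable. The integral of the left side vanishes because $|v|^2/r^2\in L^1$.
\end{proof}

\begin{lemma}\label{L22}
If $|w|=1$ and $w-h\in\dot H^1$, then $\D(w)\ge c\min_a\|w-h_a\|^2$.
\end{lemma}
\begin{proof}
The minimum is attained, since $a\mapsto\|w-h_a\|$ is continuous and coercive. We argue by contradiction, in the manner of Bianchi and Egnell \cite{BE}. After translating and dilating, we obtain $w_j=h+v_j$ with
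\[
\|v_j\|=\min_a\|w_j-h_a\|=1,\qquad \D(w_j)\to0 .
\]
We may assume that $v_j\to v$ weakly in $\dot H^1$ and almost everywhere. Put $w=h+v$. The expressions under the squares in the second line of \eqref{q} converge weakly in $L^2_{loc}$, so $\D(w)=0$.

A compactly supported modification of $w$ changes $\D$ and the Dirichlet integral by the same amount. Thus $w$ is a minimizing harmonic map. By (F3) and $v\in L^6$, we have $w=h_b$ for some $b$. The inequality $\|v_j\|\le\|v_j-v\|$ gives $2\langle v_j,v\rangle\le\|v\|^2$, and letting $j\to\infty$ gives $v=0$.

Since $|v_j|\le2$, dominated convergence shows that $\int_{B_\rho}|v_j|^4/r^2\to0$ for each $\rho$. Also
\[
\int_{r>\rho}\frac{|v_j|^4}{r^2}\le2\|v_j\|_{L^6}^3\Big(\int_{r>\rho}r^{-4}\Big)^{1/2}\le C\rho^{-1/2}.
\]
Hence $\int|v_j|^4/r^2\to0$. By \eqref{q}, $\na_{w_j}w_j\to0$ in $L^2$. Now \eqref{id} gives $\int|v_j|^2/r^2\to0$, and \eqref{D} gives $\D(w_j)\to1$, a contradiction.
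\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Extend $w$ by $h$, so that $\D(w)=\int_{B_1}|\na w|^2-8\pi$. Let $a$ attain the minimum in Lemma \ref{L22}. If $|a|<1$, we are done. Otherwise
\[
\|w-h_a\|^2\ge\int_{r>|a|}|\na h-\na h_a|^2=c'|a|
\]
with $c'>0$. Then $\|w-h\|\le C\|w-h_a\|$, and the centre $0$ can be used instead of $a$.
\end{proof}

The inequality persists for solutions of \eqref{EL} which rotate slowly from one scale to the next. A map is \emph{odd} if $u(-x)=-u(x)$.

\begin{lemma}\label{L23}
There is $\varepsilon>0$ with the following property. Let $\delta\le\varepsilon$, and let $u=Ph$ be an odd solution of \eqref{EL} in $\R^3\setminus\{0\}$, where $P\in C^2(\R^3\setminus\{0\};SO(3))$ and $r|\na P|+r^2|\na^2P|\le\varepsilon$. Then $u$ is the unique minimizer for its boundary values in every bounded domain.
\end{lemma}
\begin{proof}
For a unit field $w$ with $z=w-u\in\dot H^1$, define
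\[
\D_u(w)=\int\Big(W[w]-W[u]-W_p[u]:\na z-W_u[u]\cdot z-\tfrac12\Lambda|z|^2\Big).
\]
Since $\Lambda=(2+O(\varepsilon))r^{-2}$, the integrand equals
\begin{equation}\label{integrand}
\tfrac12|\na z|^2-|z|^2/r^2+O(\varepsilon)\big(|\na z|^2+|z|^2/r^2\big).
\end{equation}
Let $\chi_\rho=\chi(r/\rho)$ be a radial cut-off function. Test \eqref{EL} with $\chi_\rho z$, which is allowed because a point has zero capacity, and use $2u\cdot z=-|z|^2$. This gives
\begin{equation}\label{Du}
\D_u(w)=\lim_{\rho\to\infty}\int\Big(\chi_\rho(W[w]-W[u])+z\cdot W_p[u]\na\chi_\rho\Big).
\end{equation}
In particular, $\D_u(w)$ is the energy difference when $z$ has compact support.

We first show that $\D_u(w)$ does not change when $u$ is translated. For large $r$ we have $|u-u_a-\p_au|+|W_p[u]-W_p[u_a]|\le C_ar^{-2}$, where $\p_a=a\cdot\na$. Thus $u-u_a\in\dot H^1$, and $\int_{B_{\rho}}|w-u_a|=O(\rho^{5/2})$. Subtracting \eqref{Du} from the same formula for $u_a$, we get
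\[
\D_{u_a}(w)-\D_u(w)=\lim_{\rho\to\infty}\int\big(\p_au\cdot W_p[u]\na\chi_\rho-W[u]\,\p_a\chi_\rho\big)=0,
\]
because the integrand is odd in $x$.

Next we claim that
\begin{equation}\label{shift}
\|P^Tu_b-h_b\|\le C\varepsilon|b|^{1/2}.
\end{equation}
Indeed, $P^Tu_b-h_b=(P^TP_b-I)h_b$. For $r\ge2|b|$ its gradient is at most $C\varepsilon|b|r^{-2}$. For $r\le2|b|$, we have $|P-P_b|\le C\varepsilon(1+|\log(r/r_b)|)$ with $r_b=|x-b|$. There the gradient is at most $C\varepsilon\big(r^{-1}+(1+|\log(r/r_b)|)r_b^{-1}\big)$. Integration gives \eqref{shift}.

By Hardy's inequality, multiplication by $P^T$ changes the norm $\|\cdot\|$ by a factor $1+O(\varepsilon)$. So \eqref{shift} shows that $\|u_b-u\|^2$ is comparable to $|b|$, and $\|w-u_a\|$ attains its minimum over $a$. Translating $w$, we may assume that it does so at $a=0$. Put $\tilde w=P^Tw$. By \eqref{integrand} and \eqref{D},
\[
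2\D_u(w)\ge\D(\tilde w)-C\varepsilon\|z\|^2 .
\]
For every $b$, \eqref{shift} and $c_0|b|=\|h_b-h\|^2$ give
\[
\|z\|\le\|w-u_b\|\le C\|\tilde w-h_b\|+C\varepsilon|b|^{1/2}\le C\|\tilde w-h_b\|+C\varepsilon\|z\|.
\]
For small $\varepsilon$, Lemma \ref{L22} now yields $\D_u(w)\ge c\min_a\|w-u_a\|^2$.

Thus $u$ is a minimizer, and any competitor with the same energy is a translate $u_a$. If $a\ne0$, then $|u-u_a|\ge|a|/(2r)$ for large $x\perp a$, so $u_a$ is not a competitor.
\end{proof}

\section{The reduced Euler-Lagrange equation}

Write $g(t,x)=u(e^tx)$ for $x\in S^2$, and let a dot denote $\p_t$. For a tangent vector field $v$ on $S^2$ with $|v|<1$, put
\[
\Phi(v)=\sqrt{1-|v|^2}\,x+v .
\]
The Jacobi operator of the identity map of $S^2$ is $\LL=\Delta_H-2$, where $\Delta_H\ge0$ is the Hodge Laplacian. For a spherical harmonic $Y$ of degree $\ell\ge1$, it has the eigenvalue $\ell(\ell+1)-2$ on $\na Y$ and on $x\times\na Y$. Its kernel is $\K\oplus\C$, where
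\[
\K=\{\xi\times x:\xi\in\R^3\},\qquad \C=\{b-(b\cdot x)x:b\in\R^3\},
\]
and $\LL\ge4$ on the $L^2$-orthogonal complement. The fields in $\K$ are odd and those in $\C$ are even.

A map $S^2\to S^2$ close to a rotation can be written uniquely as $R\Phi(v)$, with $R\in SO(3)$ and with $v\perp\K$ small. In fact, $R$ is the orthogonal factor in the polar decomposition of $\int_{S^2}g\otimes x$. For a map which is close to a rotation at every scale we accordingly write
\[
g(t)=R(t)\Phi(v(t)),\qquad R^{-1}\dot R\,y=\omega\times y\quad(y\in\R^3).
\]
Let $\mathcal E$ be the component tangent to $S^2$ at $x$ of the vector
\[
r^2R^{-1}(I-u\otimes u)\big(-\dv W_p[u]+W_u[u]\big).
\]
This vector is orthogonal to $\Phi(v)$, so \eqref{EL} is equivalent to $\mathcal E=0$. The quantity $\mathcal E$ is a smooth function of $\alpha,\beta,x,R,\omega,\dot\omega$ and the second order jet of $v$. For $\delta=0$ it does not depend on $R$, it vanishes at $(\omega,v)=0$, and its linearization there is
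\begin{equation}\label{lin}
\LL v-\ddot v-\dot v-(\dot\omega+\omega)\times x .
\end{equation}
When $R$ and $v$ do not depend on $t$, we write $\mathcal E=\mathcal S(R,v)$.

\begin{lemma}\label{L31}
For small $\delta$ and each $R\in SO(3)$, there are a unique small odd field $V(R)\in C^{2,1/2}(S^2)$ orthogonal to $\K$ and a unique $\xi(R)\in\R^3$ such that
\begin{equation}\label{static}
\mathcal S(R,V(R))=\xi(R)\times x .
\end{equation}
They depend smoothly on $(R,\alpha,\beta)$ and vanish for $\delta=0$. Moreover,
\[
\xi(R_{\psi,n})=\mu(\psi)\,n
\]
for a smooth, odd, $2\pi$-periodic function $\mu$.
\end{lemma}
\begin{proof}
The operator $\mathcal S$ maps odd fields to odd fields. On odd fields the kernel and cokernel of $\LL$ are both $\K$. Hence $(v,\xi)\mapsto\LL v-\xi\times x$, with $v\perp\K$, is an isomorphism onto the odd fields of class $C^{0,1/2}$. The implicit function theorem applies, uniformly in $R$.

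Uniqueness gives $\xi(ORO^{-1})=O\xi(R)$ for $O\in SO(3)$. Taking for $O$ the rotations about $n$ shows that $\xi(R_{\psi,n})$ is parallel to $n$. The function $\mu$ is odd because $R_{-\psi,n}=R_{\psi,-n}$.
\end{proof}

The next lemma adapts the inequality $|\na u|^2\ge2|D|$ of \cite{BCL} to a metric which depends on the value of $u$.

\begin{lemma}\label{L32}
If $k_1=k_2$ and $\delta$ is small, then $\xi\equiv0$.
\end{lemma}
\begin{proof}
For $y\in S^2$ put $A(y)=(I+\beta y\otimes y)^{1/2}$ and $d(x,y)=|A(y)^{-1}x|$. Since $\alpha=0$, we have $2W[u]=|\na u\,A(u)|^2$. For a $C^2$ unit field $u$, define the vector field $D$ by
\[
D\cdot(X\times Y)=u\cdot(\p_Xu\times\p_Yu).
\]
Then $\dv D=0$ and $D\cdot\na u=0$.

At $x\ne0$ take a positive orthonormal frame $f_1,f_2,f_3$ with $f_3=A^{-1}x/d$, where $y=u(x)$, and put $X_i=Af_i$. Then $X_3=x/d$ and
\[
X_1\times X_2=(\det A)A^{-1}f_3=\sqrt{1+\beta}\,(\na_xd)(x,u).
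\]
Completing a square in $2W[u]=\sum_i|\p_{X_i}u|^2$ gives
\begin{equation}\label{bog}
2W[u]=|\p_{X_3}u|^2+|\p_{X_2}u-u\times\p_{X_1}u|^2+2\sqrt{1+\beta}\,\dv\big(d(x,u)D\big).
\end{equation}
A map for which both squares vanish is minimizing under smooth variations supported away from $0$, and so solves \eqref{EL}.

Let $u$ be the homogeneous extension of $g=R\Phi(v)$, with $v$ small in $C^1$. The first square vanishes. The tangential projections of $X_1,X_2$ form a positive orthonormal basis of $T_xS^2$ for the metric
\[
m_g(X)=\min_{s\in\R}|A(g(x))^{-1}(X+sx)|^2 .
\]
Since $g$ preserves orientation, the second square vanishes exactly when $g$ is conformal from $m_g$ to the round metric $m_0$. This is the equation
\begin{equation}\label{CR}
\frac{g^*m_0}{\tr(g^*m_0)}-\frac{m_g}{\tr m_g}=0,
\end{equation}
with traces taken with respect to $m_0$.

For odd $v\in C^{2,1/2}$, the left side of \eqref{CR} is a traceless symmetric tensor of class $C^{1,1/2}$, invariant under the antipodal map. It vanishes at $v=0$, $\beta=0$, and its linearization in $v$ there is the traceless symmetric part of $\na v$. This elliptic operator has kernel $\K\oplus\C$. It is onto, because $S^2$ carries no nonzero holomorphic quadratic differential. It therefore maps the odd fields orthogonal to $\K$ isomorphically onto the invariant tensors.

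By the implicit function theorem, for small $\beta$ and every $R$, equation \eqref{CR} has a small odd solution $v\perp\K$. Then $\mathcal S(R,v)=0$, and uniqueness in Lemma \ref{L31} gives $\xi(R)=0$.
\end{proof}

\begin{lemma}\label{L33}
We have
\[
\mu(\psi)=-\tfrac25\alpha\big(\sin\psi\,(1+4\cos\psi)+O(\delta)\big),
\]
where the error is $O(\delta)$ in $C^1$. If $\alpha\neq0$ and $\delta$ is small, the zeros of $\mu$ in $[0,\pi]$ are $0,\psi_*,\pi$. They are simple, and $|\cos\psi_*+\frac14|\le C\delta$.
\end{lemma}
\begin{proof}
By Lemma \ref{L32}, $\mu/\alpha$ extends to a smooth function of $(\psi,\alpha,\beta)$. It suffices to compute $\p_\alpha\mu$ at $\delta=0$. Take $R=R_{\psi,e_3}$, differentiate \eqref{static} in $\alpha$, and pair the result with $e_3\times x\in\ker\LL$. Writing $\langle\cdot\rangle$ for the average over $S^2$ and $\varrho^2=x_1^2+x_2^2$, we get
\[
\langle\varrho^2\rangle\,\p_\alpha\mu=-\big\langle\na\dv(Rh)\cdot R(e_3\times x)\big\rangle .
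\]
In cylindrical coordinates,
\[
\dv(Rh)=\frac{2\cos\psi}r+\frac{(1-\cos\psi)\varrho^2}{r^3},\qquad R(e_3\times x)=\varrho(\cos\psi\,e_\theta-\sin\psi\,e_\varrho).
\]
Since $\langle\varrho^2\rangle=\frac23$ and $\langle\varrho^4\rangle=\frac8{15}$,
\begin{align*}
\tfrac23\,\p_\alpha\mu&=\sin\psi\,\big\langle(2-4\cos\psi)\varrho^2-3(1-\cos\psi)\varrho^4\big\rangle\\
&=-\tfrac4{15}\sin\psi\,(1+4\cos\psi).
\end{align*}
The zeros of this function are simple. Also $\mu(0)=\mu(\pi)=0$, because $\mu$ is odd and periodic. The remaining assertions follow.
\end{proof}

\section{Proof of Theorems 1 and 2}

We treat \eqref{EL} as an evolution equation in $t$, following the centre manifold method for elliptic equations on cylinders \cite{Mi}. The required estimates are proved below. Write
\begin{equation}\label{rep}
g(t)=R(t)\Phi\big(V(R(t))+\phi(t)\big),\qquad \phi=\phi_0+\phi_1,
\end{equation}
with $\phi_0\in\C$ and $\phi_1\perp\K\oplus\C$, and put $Z=(\omega,\phi)$.

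The neutral directions $\C$ are controlled by the force on the defect. Suppose that $u$ is a minimizer which is smooth in a punctured ball about $0$. Inner variations along vector fields $\chi(r)b$, with $\chi=1$ near $0$ and $b\in\R^3$, give
\begin{equation}\label{force}
F(t):=\int_{\p B_{e^t}}\big(W[u]\,h-(\na u)^TW_p[u]\,h\big)=0 .
\end{equation}
For any odd map, $F$ vanishes by symmetry. For $\delta=0$,
\[
F=\int_{S^2}\Big(\tfrac12\big(|\na g|^2-|\dot g|^2\big)x-(\na g)^T\dot g\Big).
\]
This does not depend on $R$, and its linearization at $Z=0$ is
\[
\int_{S^2}\big(x\dv\phi-\dot\phi-\omega\times x\big)=-\int_{S^2}(\phi_0+\dot\phi_0).
\]
Note that integration over $S^2$ is an isomorphism from $\C$ to $\R^3$.

We combine \eqref{force} with the components of $\mathcal E=0$ in $\K$ and in $(\K\oplus\C)^\perp$. By \eqref{lin} they form a system
\begin{equation}\label{sys}
\mathcal TZ:=\big(\dot\omega+\omega,\ \dot\phi_0+\phi_0,\ \LL\phi_1-\ddot\phi_1-\dot\phi_1\big)=G(R,Z).
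\end{equation}
On $I_t=[t-1,t]$ we use the norms
\begin{align*}
|Z|_t&=\|\omega\|_{C^{1,1/2}(I_t)}+\|\phi\|_{C^{2,1/2}(I_t\times S^2)},\\
|f|_t&=\|f_1\|_{C^{0,1/2}(I_t)}+\|f_2\|_{C^{1,1/2}(I_t)}+\|f_3\|_{C^{0,1/2}(I_t\times S^2)},
\end{align*}
where $f=(f_1,f_2,f_3)$ is a right-hand side for \eqref{sys}.

The path $R$ on $I_t$ is determined by $R(t)$ and $\omega$, and $F$ involves only first derivatives of $g$. So in these norms $G|_{I_t}$ is a smooth function of $\alpha$, $\beta$, $R(t)$ and $Z|_{I_t}$. By \eqref{static} and the oddness of $V(R)$,
\begin{equation}\label{G0}
G(R,0)=(\xi(R),0,0).
\end{equation}
The derivatives of $G$ in $R(t)$ and in $Z$ vanish at $\delta=0$, $Z=0$. Hence, if $\eta$ is small and $\delta,|Z|_t,|Z'|_t\le\eta$,
\begin{equation}\label{lip}
|G(R,Z)-G(R',Z')|_t\le C\eta\big(|Z-Z'|_t+|R(t)-R'(t)|\big).
\end{equation}
The constants $C$ in this section do not depend on $\eta$ or $\delta$. We fix $\eta$ so small that all the factors $C\eta$ below are less than $\frac14$, and then take $\delta_0\le\eta^2$ small.

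Put $\|Z\|_s=\sup_te^{-|t-s|/2}|Z|_t$, and define $\|f\|_s$ in the same way.

\begin{lemma}\label{L41}
If $\sup_{t\in\R}|f|_t<\infty$, then $\mathcal TZ=f$ has a unique solution with $\sup_{t\in\R}|Z|_t<\infty$. It satisfies $\|Z\|_s\le C\|f\|_s$ for every $s$.
\end{lemma}
\begin{proof}
The first two components are given by $\int_{-\infty}^te^{\tau-t}f_i(\tau)\,d\tau$. For the third, expand in eigenfunctions of $\LL$. For $\lambda\ge4$, the bounded Green's function of $\lambda-\p_t^2-\p_t$ is
\[
(1+4\lambda)^{-1/2}\exp\Big(-\tfrac12(t-\tau)-\sqrt{\lambda+\tfrac14}\,|t-\tau|\Big)\le e^{-\frac32|t-\tau|}.
\]
Thus $\|\phi_1(t)\|_{L^2}\le\int e^{-\frac32|t-\tau|}\|f_3(\tau)\|_{L^2}\,d\tau$. Interior Schauder estimates give the stated bound. A bounded solution of $\mathcal TZ=0$ vanishes mode by mode.
\end{proof}

\begin{lemma}\label{L42}
Let $(R,Z)$ solve \eqref{sys} on $(-\infty,0]$, with $|Z|_t\le\eta$ for all $t\le0$. Then, for $s\le-1$,
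\begin{equation}\label{mod}
\big|Z-(\xi(R(s)),0)\big|_s\le C\eta\big(|\xi(R(s))|+e^{s/2}\big).
\end{equation}
For a solution on $\R$ with $\sup_t|Z|_t\le\eta$, this holds for all $s$ without the term $e^{s/2}$.
\end{lemma}
\begin{proof}
Fix $s$, and put $Z^0=(\xi(R(s)),0)$ and $m=\sup_{t\le0}e^{-|t-s|/2}|Z|_t$. Integrating $\omega$ gives $|R(t)-R(s)|\le Ce^{|t-s|/2}m$. By \eqref{G0}, the constant $Z^0$ satisfies $\mathcal TZ^0=G(R(s),0)$. So \eqref{lip} yields
\[
|\mathcal T(Z-Z^0)|_t\le C\eta\,e^{|t-s|/2}m\qquad(t\le0).
\]
Apply Lemma \ref{L41} to $\chi(t)(Z-Z^0)$, where $\chi=1$ for $t\le-1$ and $\chi=0$ for $t\ge-\frac12$. The commutator terms are supported in $[-1,0]$ and are bounded by $C\eta$. Hence
\[
\sup_{t\le0}e^{-|t-s|/2}|Z-Z^0|_t\le C\eta\,(m+e^{s/2}).
\]
In particular $m\le C(|\xi(R(s))|+e^{s/2})$, and \eqref{mod} follows. For a solution on $\R$, translate the endpoint $0$ to $+\infty$.
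\end{proof}

The following compactness argument is that of \cite[\S6.1]{AL}; see also \cite[\S3.3]{BL}.

\begin{lemma}\label{L43}
If $\delta_0$ is small enough, there is $\rho_0>1$ such that the following statements hold for $\delta\le\delta_0$.
\begin{enumerate}
\item[(i)] Let $u$ be a minimizer in $B_{\rho_0}$ which is singular at $0$. Then $u$ is smooth in $\overline B_1\setminus\{0\}$, and either $u$ or $-u$ has the form \eqref{rep}, solves \eqref{sys} and satisfies $|Z|_t\le\eta$ for all $t\le0$.
\item[(ii)] Every nonconstant minimizer in $\R^3$ has a singular point.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u_j$ be minimizers in $B_{\rho_j}$ with constants $\delta_j\to0$, where $\rho_j\to\infty$. By (F2) and (F3), a subsequence converges strongly to a constant or to $\pm Rh(\cdot-a)$. By (F1), the convergence is smooth away from $a$.

If every $u_j$ is singular at $0$, then $\rho^{-1}\int_{B_\rho}|\na u_j|^2\ge\varepsilon_0$ for each $\rho$ and all large $j$, so the limit is $\pm Rh$. Therefore, for small $\delta_0$ and large $\rho_0$, any $u$ as in (i) is as close as we wish to some $\pm Rh$ in $C^3(\overline B_1\setminus B_{1/4})$. The same holds for $u(\lambda x)$, for every $\lambda\le1$. The sign is the degree on spheres, so it does not depend on $\lambda$. Together with \eqref{force}, this proves (i).

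By (F1), a nonconstant minimizer in $\R^3$ satisfies $\int_{B_1}|\na u|^2>\varepsilon_0$ after a dilation. If (ii) failed, a sequence of smooth such maps with $\delta_j\to0$ would converge to some $\pm Rh(\cdot-a)$. Its members would eventually have nonzero degree on $\p B_1(a)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $R_0\in SO(3)$. The set $\mathcal Z=\{Z:\sup_{t\in\R}|Z|_t\le\eta\}$ is complete for the distance $\|Z-Z'\|_0$. Given $Z\in\mathcal Z$, let $R$ be the path with angular velocity $\omega$ and $R(0)=R_0$. Then $|R(t)-R'(t)|\le Ce^{|t|/2}\|Z-Z'\|_0$. By \eqref{G0} and \eqref{lip},
\[
|G(R,Z)|_t\le C\delta+C\eta|Z|_t,\qquad \|G(R,Z)-G(R',Z')\|_0\le C\eta\|Z-Z'\|_0 .
\]
By Lemma \ref{L41}, the map $Z\mapsto\mathcal T^{-1}G(R,Z)$ is a contraction of $\mathcal Z$. Its fixed point satisfies $\sup_t|Z|_t\le C\delta$. Let $u_{R_0}$ be the corresponding map \eqref{rep}. The rotation $R_0$ is recovered from $u_{R_0}|_{S^2}$, so these maps are distinct.

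The contraction preserves the condition that $\phi$ is odd, so $u_{R_0}$ is odd. The component of $\mathcal E$ in $\C$, which was omitted from \eqref{sys}, then vanishes by symmetry. Hence $u_{R_0}$ solves \eqref{EL}. Uniqueness of the fixed point gives the stated equivariance, and also
\begin{equation}\label{flow}
u_{R_0}(e^tx)=u_{R(t)}(x).
\end{equation}

We can write $u_{R_0}=Ph$, where $P$ is $R(t)$ times the smallest rotation taking $x$ to $\Phi(V+\phi)$. Then $r|\na P|+r^2|\na^2P|\le C\delta$. By Lemma \ref{L23}, $u_{R_0}$ is the unique minimizer for its boundary values in every bounded domain. By (F1) it is smooth away from $0$.

Conversely, let $u$ be a nonconstant minimizer in $\R^3$. By Lemma \ref{L43}(ii), it has a singular point, which we translate to $0$. Lemma \ref{L43}(i), applied to all dilations of $u$, shows that $u$ or $-u$ gives a solution of \eqref{sys} in $\mathcal Z$. This solution is the fixed point for $R_0=R(0)$. This proves (i).

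If $\xi(R_0)=0$, then the fixed point is $Z=0$ by \eqref{G0}, and $u_{R_0}$ is homogeneous. With Lemma \ref{L32}, this proves (ii).

Now let $R_0=R_{\psi,n}$. By equivariance, $R(t)$ commutes with all rotations about $n$. Thus $R(t)=R_{\psi(t),n}$ and $\omega=\dot\psi\,n$. Lemma \ref{L42} gives
\[
|\dot\psi-\mu(\psi)|\le\tfrac14|\mu(\psi)|\qquad\text{on }\R .
\]
If $\mu(\psi(0))\ne0$, then $\psi(t)$ is strictly monotone and connects the two adjacent zeros of $\mu$. In particular, $u_{R_0}$ is not homogeneous. Now (iii) and (iv) follow from \eqref{flow} and Lemma \ref{L33}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
After a translation, a dilation and possibly a change of sign, Lemmas \ref{L43}(i) and \ref{L42} apply to $u$. Write $\xi=\xi(R(t))$. If $\alpha=0$, then $\xi=0$ and $|Z|_t\le Ce^{t/2}$. So $R(t)$ converges as $t\to-\infty$, and \eqref{rate} holds with $\gamma=\frac12$.

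Let $\alpha\ne0$, and define $\mathcal M(R_{\psi,n})=\int_0^\psi\mu$. This is a $C^1$ function of $\tr R=1+2\cos\psi$. Since $\frac d{dt}\tr R=-2\sin\psi\;n\cdot\omega$, estimate \eqref{mod} gives
\begin{equation}\label{lyap}
\frac d{dt}\mathcal M(R(t))=\xi\cdot\omega\ge\frac12|\xi|^2-Ce^t\qquad(t\le-1).
\end{equation}
Hence $Y(t)=\int_{-\infty}^t|\xi|^2$ is finite. As $\xi$ is Lipschitz in $t$, it tends to $0$ as $t\to-\infty$. Therefore the angle of $R(t)$ converges to a zero $\psi_\infty$ of $\mu$.

The zeros of $\mu$ are simple. So, for very negative $t$, the function $\mathcal M(R(t))$ differs from its limit by at most $K|\xi|^2$, where $K\ge1$ depends only on the Frank constants. Integrating \eqref{lyap} gives $Y\le2K\dot Y+Ce^t$. With $\gamma=1/(4K)$, this implies $Y(t)=O(e^{2\gamma t})$. By \eqref{mod} and the Cauchy-Schwarz inequality,
\[
\int_{t-1}^t|\omega|=O(e^{\gamma t}).
\]
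Thus $R(t)$ converges at the rate $e^{\gamma t}$ to a rotation $R_\infty$ with $\xi(R_\infty)=0$. Using \eqref{mod} once more, we get $|Z|_t=O(e^{\gamma t})$. Since $u_{R_\infty}=R_\infty\Phi(V(R_\infty))$, this proves \eqref{rate}. The map $U$ is unique because it is the limit of the dilations of $u$.

To prove (i), note that by Lemma \ref{L33} the attracting angles are exactly the strict local minima of $\mathcal M$ on $[0,\pi]$. By (F1), $u_j\to u$ smoothly on compact subsets of a punctured ball about $a$, where $u$ has degree $\pm1$ on spheres. So $u_j$ has a singular point $a_j\to a$. By Lemma \ref{L43}(i), it is the only one in a ball of fixed radius.

Let $R_j(t)$ be the path associated with $u_j$ at $a_j$, after a common dilation. By \eqref{lyap},
\[
\mathcal M(R_j(t))\le\mathcal M(R_j(t_1))+Ce^{t_1}\qquad(t\le t_1\le-1),
\]
and $R_j(t_1)\to R(t_1)$ as $j\to\infty$. Choose $t_1$ very negative and then $j$ large. The angle of $R_j(t)$ then stays in a small neighbourhood of $\psi_\infty$ for all $t\le t_1$, so its limit is $\psi_\infty$.

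To prove (ii), let $U=\pm u_R$, and let $R'$ be a rotation with the same axis and a slightly different angle. By Lemma \ref{L42}, $u_{R'}\to u_R$ in $C^2(S^2)$ as $R'\to R$. By parts (i) and (iv) of Theorem \ref{T1}, $\pm u_{R'}$ is the unique minimizer for its boundary values, and its defect is of attracting type.
\end{proof}

\section{Proof of Theorem 4}

The proof uses standard arguments from \cite{Gi} to show that a truncation of the cubic term is never active. In the $L_4$ term, replace the factor $Q_{lk}$ by the corresponding entry of the projection of $Q$ onto the ball $\{|Q|\le M+1\}$. The new density $\tilde f_E$ satisfies
\[
\big|\tilde f_E-\tfrac{L_1}2|\na Q|^2\big|\le\varepsilon|\na Q|^2,\qquad\varepsilon=C(M+2)\delta_1 .
\]
For small $\varepsilon$ it is a positive definite quadratic form in $\na Q$, so the modified energy has a minimizer $Q=Q_L$. We show that, for $\varepsilon\le\varepsilon_1$, this minimizer is bounded by a constant. Both $\varepsilon_1$ and the constant will depend only on $\mathsf a,\mathsf b,\mathsf c,L_1$. We then take $M$ to be that constant and choose $\delta_1$ accordingly.

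Dilate so that $L=1$. If the original $L$ is small, the dilated boundary is nearly flat at unit scale, and the boundary values have an extension $\bar Q$ with $|\bar Q|+|\na\bar Q|\le C$. Fix $x_0\in\overline\Omega$, and put $\Omega_r=\Omega\cap B_r(x_0)$ and $e=|\na Q|^2+|Q|^4$.

For $2\le s<t\le3$, compare $Q$ with $Q-\chi(Q-\bar Q)$, where $\chi$ is a cut-off function between $B_s(x_0)$ and $B_t(x_0)$. The quartic growth of $f_B$ and Young's inequality give
\[
\int_{\Omega_s}e\le C\int_{\Omega_t\setminus\Omega_s}e+C(t-s)^{-4}.
\]
Hole filling and \cite[Ch.~V, Lemma 3.1]{Gi} give $\int_{\Omega_2}e\le C$. Hence $\|Q\|_{L^6(\Omega_1)}\le C$.

For $r\le1$, let $H$ be the harmonic replacement of $Q$ in $\Omega_r$. By the Sobolev inequality for $H-Q$, we have $\|H\|_{L^6(\Omega_r)}\le C$. Minimality and the Poincar\'e inequality give
\begin{align*}
\int_{\Omega_r}|\na(Q-H)|^2&\le C\varepsilon\int_{\Omega_r}|\na Q|^2+C\int_{\Omega_r}(1+|Q|^3+|H|^3)|Q-H|\\
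&\le C\varepsilon\int_{\Omega_r}|\na Q|^2+Cr\|\na(Q-H)\|_{L^2(\Omega_r)} .
\end{align*}
Combine this with the interior and boundary decay estimates for harmonic functions. For balls contained in $\Omega$ or centred on $\p\Omega$, we obtain
\[
\int_{\Omega_\rho}|\na Q|^2\le C\big((\rho/r)^3+\varepsilon\big)\int_{\Omega_r}|\na Q|^2+Cr^2\qquad(\rho\le r\le1).
\]
For $\varepsilon\le\varepsilon_1$, \cite[Ch.~III, Lemma 2.1]{Gi} yields $\int_{\Omega_\rho}|\na Q|^2\le C\rho^{3/2}$ for all centres. By Morrey's lemma, $Q$ is uniformly H\"older continuous at unit scale. Together with the $L^4$ bound, this gives $|Q|\le M$.

Since $\tilde f_E=f_E$ for $|Q|\le M+1$, the map $Q_L$ has the stated minimizing property. For every $P\in W^{1,2}_{Q_0}(\Omega;S_*)$,
\[
\int_\Omega f_E(Q_L,\na Q_L)+\frac1L\int_\Omega\big(f_B(Q_L)-\min f_B\big)\le\int_\Omega f_E(P,\na P).
\]
As in \cite{MZ,FH}, a subsequence converges weakly to an $S_*$-valued map $Q_*$. By lower semicontinuity, $Q_*$ minimizes $\int_\Omega f_E$ in $W^{1,2}_{Q_0}(\Omega;S_*)$. Taking $P=Q_*$ shows that the elastic energies converge. Since $f_E$ is uniformly convex in $\na Q$ for $|Q|\le M$, the convergence is strong.

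On each ball, $Q_*$ lifts to a map $u\in W^{1,2}$ with values in $S^2$, by \cite{BZ}. This map is a minimizer of \eqref{OF} with the constants \eqref{kL}. After decreasing $\delta_1$, these constants satisfy $\delta\le\delta_0$, so Theorem \ref{T2} applies. \qed

\end{document}
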